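# Sum-free subsets of lattice cubes: the exact maximum, stability, and the Cameron–Erdős theorem in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $d\ge2$ and all large $n$, we determine the largest sum-free subsets of $[n]^d$ exactly and show that nearly largest sets are close to them. We also find an asymptotic formula for the number of sum-free subsets of $[n]^d$. It is within a constant factor of $2^M$, where $M$ is the maximum size. The exact maximum and the counting formula are new already for $d=2$.

## 1. Introduction

A set is *sum-free* if it contains no *Schur triple* $x+y=z$, where $x=y$ is allowed. Write $s(x)$ for the sum of the coordinates of $x$. Let $f_j$ be the density of a sum of $j$ independent uniform variables on $[0,1]$. Let $u=u_d$ maximise $\int_u^{2u}f_d$, and call the maximum $c_d$. The slab $\{un\le s<2un\}$ is sum-free and has asymptotic density $c_d$ in $[n]^d$.

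### Previous results

The literature is cited from memory.

* **Size.** Elsholtz and Rackham [ER] proved that the maximum size in $[n]^2$ is $\frac35n^2+O(n)$, as Cameron had conjectured. Lepsveridze and Sun [LS] proved that the maximum density tends to $c_d$ for $d=3,4$. Keevash and Lim [KL] proved this for all $d$.
* **Shape.** Liu, Wang, Wilkes and Yang [LWWY] proved a qualitative stability theorem for $d=2$.
* **Number.** Green [G1] and Sapozhenko [S] proved the Cameron–Erdős conjecture that $[n]$ has $O(2^{n/2})$ sum-free subsets. Ghosal [Gh] proved that $[n]^2$ has $2^{0.6n^2+O(n)}$, as conjectured in [ER].

I know of no $d\ge2$ for which either the exact maximum or the order of magnitude of the number of sum-free sets was known.

### New results

For $1\le k\le dn$, define
$$S_k=[n]^d\setminus\Big(\{p\in[1,n-1]^d:s(p)<k\}\cup\{p\in[2,n]^d:s(p)\ge2k\}\Big),\qquad M=\max_k|S_k|.$$
Summands always lie in $[1,n-1]^d$ and sums in $[2,n]^d$, so $S_k$ is sum-free. It consists of the slab $\{k\le s<2k\}$ and some points on the faces of the cube. For $d\ge3$ and $k\approx un$ there are order $n^{d-1}$ such extra points, so the slab itself is not optimal.

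In the following theorems, $d\ge2$ is fixed and $n\ge n_0(d)$. Throughout, $c,C$ denote positive constants depending only on $d$.

**Theorem 1 (exact maximum).** The largest sum-free subsets of $[n]^d$ are precisely the sets $S_k$ with $|S_k|=M$.

**Theorem 2 (shape).** Every sum-free $S\subseteq[n]^d$ satisfies
$$\min_k|S\triangle S_k|\le Cn^{d/2}\sqrt{M-|S|}.$$

**Theorem 3 (Cameron–Erdős in dimension $d$).** All but at most $2^{M-cn}$ sum-free subsets of $[n]^d$ are contained in some $S_k$. The total number of sum-free subsets is
$$\big(1+O(2^{-cn})\big)\sum_{k=1}^{dn}2^{|S_k|}=\Theta(2^M).$$

For $d=2$ and $k$ near $4n/5$,
$$|S_k|=n^2-\binom{k-1}2-\binom{2n-2k+2}2=\frac{3n(n+1)}5+\frac{1-(10k-8n-9)^2}{40}.$$
So for large $n$ the planar maximum is exactly $\lfloor 3n(n+1)/5\rfloor$, and the number of sum-free subsets of $[n]^2$ is asymptotic to
$$2^{3n(n+1)/5}\sum_{k\in\mathbb Z}2^{(1-(10k-8n-9)^2)/40}.$$
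The last sum depends only on $n\bmod5$.

The central result is a linear stability theorem that allows tilted slabs. Fix a small $\varepsilon_0=\varepsilon_0(d)>0$. Let $\ell$ be a linear form with all coefficients within $\varepsilon_0$ of $1$, and let $|\kappa-un|\le\varepsilon_0n$. Define:

* a *lower outlier* to be a point $p\in[1,n-1]^d$ with $\ell(p)<\kappa$;
* an *upper outlier* to be a point $p\in[2,n]^d$ with $\ell(p)\ge2\kappa$.

The remaining points of $[n]^d$ form a sum-free set $\Sigma$, called a *template*. It is *straight* if $\ell=s$ and $\kappa$ is an integer, so that $\Sigma=S_\kappa$. Put $\operatorname{pen}(\Sigma)=0$ for straight templates and $\operatorname{pen}(\Sigma)=n^{d-1}$ otherwise, and let
$$\operatorname{dist}(S)=\min_\Sigma\big(|S\setminus\Sigma|+\operatorname{pen}(\Sigma)\big).$$

**Theorem 4.** Every sum-free $S\subseteq[n]^d$ satisfies $\operatorname{dist}(S)\le C(M-|S|)$.

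### Inputs and credit

Passing to axis-parallel fibres and seeking a dual certificate through couplings of slices is the method of [LS], completed in all dimensions in [KL]. I reprove what is needed and claim no novelty for the existence of the couplings. The new ingredients are a rigidity inequality valid up to the boundary of a slice (§4), a certificate precise enough for exact results (§5), and a multiscale count (§7).

Besides Prékopa's theorem that marginals of log-concave functions are log-concave, we use three published results.

**(A)** [LWWY], used only for $d=2$. For every $\gamma>0$ there is $\delta>0$ such that, for large $n$, every sum-free $S\subseteq[n]^2$ with $|S|>(\frac35-\delta)n^2$ lies in $\{(\frac45-\gamma)n\le s<(\frac85+\gamma)n\}$.

**(B)** Containers [BMS, ST]. Let $\varepsilon>0$. Consider a regular 3-uniform hypergraph on $V$ vertices, of sufficiently large degree in terms of $\varepsilon$, in which any two vertices lie in at most one edge. There is a family of at most $2^{\varepsilon V}$ vertex sets, each spanning at most an $\varepsilon$ fraction of the edges, such that every independent set lies in one of them.

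**(C)** Removal [G2]. For every $\varepsilon>0$ there is $\delta>0$ with the following property. If subsets $X,Y,Z$ of a finite abelian group $G$ have at most $\delta|G|^2$ solutions of $x+y=z$, then all solutions can be destroyed by deleting at most $\varepsilon|G|$ elements from each set.

We write $D=d-1$, $\mathbf 1$ for an all-ones vector, and $\mathbf e_i$ for a unit vector. The positive and negative parts of a real number $a$ are $a^+,a^-\ge0$.

## 2. The densities $f_j$

For $j\ge2$, the function $f_j$ is Lipschitz, log-concave and symmetric about $j/2$, and $f_j(x)\le x^{j-1}/(j-1)!$ for $x\geq0$. Inclusion–exclusion gives
$$\#\{x\in\{0,\dots,m\}^j:s(x)=a\}=m^{j-1}f_j(a/m)+O(m^{j-2}).\tag{1}$$

Say that $f_j$ has *type* $\tau$ if $f_j(j/2+y)e^{y^2/(2\tau)}$ is nonincreasing for $y\ge0$. Types add under convolution. Indeed, a centred density of type $\tau$ is a positive mixture of functions $e^{-y^2/(2\tau)}1_{|y|\le a}$. The convolution of two such functions, multiplied by $e^{y^2/(2\tau+2\tau')}$, equals
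$$\int\exp\Big(-\frac{\tau+\tau'}{2\tau\tau'}\Big(z-\frac{\tau y}{\tau+\tau'}\Big)^2\Big)1_{|z|\le a}\,1_{|y-z|\le a'}\,dz.$$
This is even in $y$, and log-concave by Prékopa's theorem.

The explicit formulas for $f_2,f_3,f_4$ give the following values of $-f_j'/f_j$ at $j/2+y$.

* For $j=2$, it is $1/(1-y)\ge4y$.
* For $j=3$, it is $2y/(\frac34-y^2)$ for $y\le\frac12$ and $2/(\frac32-y)$ afterwards. Both are at least $8y/3$.
* For $j=4$, it is $(2y-\frac32y^2)/(\frac23-y^2+\frac12y^3)$ for $y\le1$ and $3/(2-y)$ afterwards. Both are at least $5y/2$. The first claim amounts to $(1-y)[4(1-y)^2-6y(1-y)+6y^2]+y^3\ge0$.

Thus every $f_j$ with $j\ge2$ has type $j/8$, and $f_4$ has type $2/5$. If $j\ge4$ and $j\ne5$, write $j=4q+r$ with $q\ge1$ and $r\in\{0,2,3,5\}$. Since $j\le 9q$, the function $f_j$ has type $j/8-q/10<0.114j$.

Put $f=f_d$ and $h=f_{d-1}$. By symmetry and the type bound, $2f(2x)-f(x)$ changes sign exactly once on $(0,d)$. It does so at $u\in(d/3,d/2)$, with slope bounded away from zero. With $v=d-2u$, we have
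$$0<v<u,\qquad f(u)=2f(v).\tag{2}$$
By (1), $|S_{k+1}|-|S_k|=n^D(2f(2k/n)-f(k/n))+O(n^{d-2})$. Summing gives
$$|S_k|\le M-cn^{d-2}(k-un)^2\qquad\text{when }|k-un|\ge C.\tag{3}$$

**Lemma 5.** Let $d\ge3$. Then $u\le0.38d$. There is $\theta_0<1$ such that, for $0\le y\le u-1$,
$$2h(u-1-y)+4h(v-1-y)\le\theta_0h(u+y/2),\qquad 2h(u-1-y)\le\theta_0h(v+y/2),$$
and both right sides are positive.

*Proof.* By (2) and the type $d/8$ of $f$,
$$\ln2\ge\tfrac4d\big[(d/2-v)^2-(d/2-u)^2\big]=\tfrac{4u}d(3u-d)\ge\tfrac43(3u-d).$$
Hence $u<d/3+0.174$, which is less than $0.38d$ for $d\ge4$. For $d=3$, solving (2) gives $u=(15-\sqrt{15})/10<1.12$.

Next we show that $h(u)>4h(u-1)$. For $d\notin\{3,4,6\}$, the type bound gives
$$\ln\frac{h(u)}{h(u-1)}\ge\frac{d/2-u}{0.114D}\ge\frac{0.164}{0.114}>\ln4.$$
The remaining cases are direct:

* For $d=3$, the ratio is $(2-u)/(u-1)>4$.
* For $d=4$, we have $h(u)\ge f_3(4/3)=13/18$ and $h(u-1)\le0.51^2/2$.
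* For $d=6$, we have $h(u)\ge f_5(2)=11/24$ and $h(u-1)\le1.18^4/24$.

By log-concavity, $h(v-t)/h(u-t)$ is nonincreasing on $[0,1]$. Its average with weight $h(u-t)$ is $f(v)/f(u)=\frac12$. So $h(v)\ge h(u)/2$ and $h(v-1)\le h(u-1)/2$. This proves the lemma at $y=0$, with $\theta_0=4h(u-1)/h(u)$.

Finally, let $(a,b)$ be one of $(u-1,u)$, $(v-1,u)$, $(u-1,v)$. Then $0<b+y/2<D$ and
$$a-y\le b+y/2\le D-(a-y).$$
The function $\psi=(\ln h)'$ is nonincreasing and odd about $D/2$. Hence $|\psi(b+y/2)|\le\psi(a-y)$ as long as $a-y>0$. It follows that $h(a-y)/h(b+y/2)$ is nonincreasing in $y$. ∎

## 3. Coupling three slices

**Lemma 6.** Let $I_1,I_2,I_3$ be integer intervals whose midpoints have integer sum $m$. Put $l_r=|I_r|-1$, $\nu=\frac12\sum_r l_r$ and $b_r=\nu-l_r$, and suppose that all $b_r\ge0$. Then the hexagon
$$H=\{q\in I_1\times I_2\times I_3:s(q)=m\}$$
carries a probability measure with uniform marginals on the $I_r$. If all $b_r\ge\varepsilon\nu$ and $\nu\ge\nu_0(\varepsilon)$, the measure can be chosen to give every point mass at least $c(\varepsilon)\nu^{-2}$.

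*Proof.* Translate so that $I_r=[0,l_r]$ and $m=\nu$.

*Existence.* Suppose first that some $b_r$ vanishes, say $b_1$. Then $l_1=\nu=l_2+l_3$. Choose $p$ uniformly in $[0,1]$. Given $p$, let $q_2,q_3$ be independent binomials with parameters $(l_2,p)$ and $(l_3,p)$. Each of $q_2$, $q_3$ and $q_1=\nu-q_2-q_3$ is then uniform.

Otherwise we use induction on $\nu$. Let $\partial H$ consist of the $2\nu$ points having some coordinate at an endpoint of its interval. The $r$th marginal of counting measure on $\partial H$ is $b_r+1$ at the endpoints of $I_r$, and $2$ elsewhere. It therefore equals
$$(2\nu+w_r)U_r-w_rU_r',\qquad w_r=(l_r-1)(b_r-1),$$
where $U_r,U_r'$ are the uniform distributions on $I_r$ and on its interior.

Replacing $I_r$ by its interior increases $b_r$ by one and decreases the other two $b$'s by one. Let $\pi_r$ be the measure given by induction for these smaller intervals. Then
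$$\pi=\frac{1_{\partial H}+\sum_rw_r\pi_r}{2\nu+\sum_rw_r}$$
has marginals $U_1,U_2,U_3$.

*Lower bound near the boundary.* Here constants depend on $\varepsilon$. View the recursion as a process that either shrinks an interval, or stops and outputs a uniform point of the current boundary. During the first $\varepsilon\nu/2$ steps, all $w_r$ have order $\nu^2$. So each step stops with probability of order $1/\nu$, and otherwise shrinks any given interval with probability at least $c$.

Generate the sequence of shrinkings first, and the stopping decisions afterwards. For a suitable $L=\lfloor c\nu\rfloor$, with probability at least $\frac12$ each interval is shrunk at least $2L$ times during these steps. Define the *collar* to be the set of points of $H$ with some coordinate at distance less than $2L$ from an endpoint. On the event above, every collar point lies on the current boundary at some step. It therefore has mass at least $c\nu^{-2}$.

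*Lower bound everywhere.* Let $q$ be outside the collar, and put $z=q-\frac12(l_1,l_2,l_3)$. Order the indices so that $z_1\ge z_2\ge z_3$. The sets
$$q+L\{(1,-1,0),(0,1,-1),(2,0,-2)\},\qquad q+L\{(0,0,0),(1,1,-2),(2,-1,-1)\}$$
lie in $H$ and have the same marginals. At each point of the first set, $\|z\|_2^2$ is larger than at $q$ by at least $2L^2$.

Let $G_i$ be the union of the collar and the points of $H$ with $\|z\|_2^2\ge\nu^2-2iL^2$. Thus $G_0$ is the collar. Suppose all points of $G_i$ have mass at least $\eta$. For every $q\in G_{i+1}\setminus G_i$, subtract $\eta/24$ from each point of the first set and add it to each point of the second. Each point loses mass at most 12 times, so all points of $G_{i+1}$ now have mass at least $\eta/24$. After boundedly many rounds, $G_i=H$. ∎

For each hexagon, fix a measure with uniform marginals whose smallest point mass is as large as possible.

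Let $j\geq2$, and let $a_1,a_2,a_3$ be nonnegative integers with sum $jm$. A *table* is a nonnegative integer $3\times j$ matrix with column sums $m$ and row sums $a_r$. Its $r$th row lies in the slice
$$P_r=\{x\in\{0,\dots,m\}^j:s(x)=a_r\}.$$
A *coupling* is a probability measure on tables under which each row is uniform on its slice.

Suppose two columns of a table have sum $(\sigma_1,\sigma_2,\sigma_3)$. The intervals $I_r=[\max(0,\sigma_r-m),\min(m,\sigma_r)]$ have midpoints summing to $m$. Their lengths $\min(\sigma_r,2m-\sigma_r)$ satisfy the triangle inequalities. We *resample* the two columns by drawing the first from the measure on this hexagon and keeping their sum fixed. In each row separately, this redistributes the two entries uniformly subject to their sum. In particular, resampling takes couplings to couplings.

**Lemma 7.** Couplings exist.

*Proof.* Tables exist, by filling in entries greedily. Consider the finite Markov chain that resamples a uniformly random pair of columns. Each row performs a symmetric irreducible Markov chain on its slice. Hence any stationary distribution of the table chain is a coupling. ∎

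## 4. Rigidity

Now take $j=d$, with $(a_1,a_2,a_3)/m$ close to $(u,u,v)$.

Each $x\in P_r$ extends to a table whose other rows $r'$ are entrywise within $1$ of
$$\frac{a_{r'}}{dm-a_r}(m\mathbf 1-x).$$
To see this, round one of these two vectors while preserving its sum; the other row is then determined. We call these rows the *partners* of $x$. Both partner maps are $O(1)$-to-one.

Identify a point of a slice with its first $D$ coordinates. A *null triple* consists of affine functions $L_r(x)=\langle\beta,x\rangle+\beta^{(r)}$ on $\mathbb R^D$ with $\langle\beta,m\mathbf 1\rangle+\sum_r\beta^{(r)}=0$. Its values on the three rows of any table sum to zero.

**Proposition 8.** Let $m$ be large and $(a_1,a_2,a_3)/m$ sufficiently close to $(u,u,v)$. Suppose that $\alpha_r:P_r\to\mathbb R$ satisfy
$$\Delta:=\alpha_1(x)+\alpha_2(y)+\alpha_3(w)\ge0$$
on every table $(x,y,w)$. Put $\sigma=\sum_r\mathbb E_{P_r}\alpha_r$. Then some null triple satisfies
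$$\sum_r\mathbb E_{P_r}|\alpha_r-L_r|\le C\sigma.$$

*Proof.* It suffices to take any sequence of instances with $m\to\infty$ and $(a_r/m)\to(u,u,v)$, and to prove the bound with some constant along a subsequence. Every coupling has $\mathbb E\Delta=\sigma$. Subtracting a null triple changes neither $\Delta$ nor $\sigma$.

Put $\mu=(u,u,v)/d$, so that $\mu_3<\mu_1=\mu_2<\frac12$. A *real table* is a nonnegative real $3\times d$ matrix with column sums $1$ and row sums $d\mu_r$. Its rows lie in the corresponding real slices of $[0,1]^d$. Let $\omega^0$ be the real table with all columns equal to $\mu$.

**Step 1: couplings with a positive density.** Call a real table $\omega$:

* *charged* if, for every neighbourhood $O$ of $\omega$, there are couplings giving $mO$ mass bounded away from zero for large $m$;
* *heavy* if, for some neighbourhood $O$, some $c>0$ and all large $m$, there is a coupling giving every table in $mO$ mass at least $cm^{-2D}$.

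In the second case, the sum of $\Delta$ over the tables in $mO$ is $O(\sigma m^{2D})$.

A *good move* changes two columns of a real table while preserving their sum, provided all three entries of that sum are less than $1$. Good moves are reversible.

Both properties are preserved by good moves. Indeed, suppose $\omega,\omega'$ differ by a good move. The corresponding real hexagon has nonempty interior and varies continuously. So for every table sufficiently near one of $m\omega,m\omega'$, its hexagon has at least $cm^2$ points in a prescribed rescaled neighbourhood of the other. By Lemma 6, resampling moves between any two points of this hexagon with probability at least $cm^{-2}$. Both claims follow by resampling the given couplings.

Call a real table *simple* if its columns are collinear and, for each $r$, the entries in row $r$ are at most $1-\mu_r$. A simple table can be taken to $\omega^0$ by good moves. To do this, repeatedly take columns $p,p'$ strictly on opposite sides of $\mu$, and replace them by $\mu$ and $p+p'-\mu$. The table remains simple. The move is good because, for each $r$, either $p_r=p'_r=\mu_r<\frac12$, or one of the two entries is less than $\mu_r$.

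Pass to a subsequence along which some rescaled couplings converge weakly. The first row of the limit is uniform on its real slice. Hence the compact support of the limit contains a table with constant first row. This table is charged, and it is simple because $\mu_1=\max_r\mu_r$. So $\omega^0$ is charged.

Successively resampling columns $(1,2),(2,3),\dots,(d-1,d)$ takes any table near $m\omega^0$ to any other such table with probability at least $cm^{-2D}$: one fixes the columns in turn. Therefore $\omega^0$ is heavy, and so is every simple table. For $d=2$, every real table is one good move from $\omega^0$, and hence is heavy.

**Step 2: linearity near the centre.** This step follows the pattern of Blum–Luby–Rubinfeld linearity testing and Hyers–Ulam stability.

Use a table $m\omega^0+o(m)$ as origin, so that $\Delta(x,y)=\alpha_1(x)+\alpha_2(y)+\alpha_3(-x-y)$ for $x,y\in\mathbb Z^D$. Take $L=\lfloor cm\rfloor$ with $c$ small, and let $V_a=[-aL,aL]^D\cap\mathbb Z^D$. By Step 1, the mean of $\Delta$ on $V_3\times V_3$ is $O(\sigma)$.

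For $z\in V_1$,
$$[\alpha_1(x+z)-\alpha_1(x)]-[\alpha_2(y+z)-\alpha_2(y)]=\Delta(x+z,y)-\Delta(x,y+z).$$
Averaging over $x,y\in V_2$ shows that, for every $z\in V_1$, there is a number $\phi(z)$ with
$$\mathbb E_{x\in V_2}|\alpha_r(x+z)-\alpha_r(x)-\phi(z)|=O(\sigma)\qquad(r=1,2).$$
Consequently, for some $\xi=O(\sigma)$, we have $|\phi(z+z')-\phi(z)-\phi(z')|\le\xi$ whenever $z,z',z+z'\in V_1$.

Subtract a linear function from $\phi$ so that $\phi(L\mathbf e_i)=0$ for all $i$. Let $Y$ be the maximum of $|\phi(t\mathbf e_i)|$ over $0\le t\le L$. For $t\le L/2$, doubling gives $|\phi(t\mathbf e_i)|\le(Y+\xi)/2$. For larger $t$, comparison with $L-t$ costs a further $\xi$. Thus $Y\le3\xi$, and approximate additivity gives $\phi=O(\sigma)$ throughout $V_1$.

It follows that, on $V_{1/2}$, the functions $\alpha_1,\alpha_2$ are within $O(\sigma)$ in mean of affine functions with a common linear part. Subtract the corresponding null triple. Averaging
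$$|\alpha_3(w)|\le\Delta(x,-x-w)+|\alpha_1(x)|+|\alpha_2(-x-w)|$$
shows that all three $|\alpha_r|$ now have mean $O(\sigma)$ on $V_{1/4}$.

**Step 3: propagation.** Call a point of the $r$th real slice *tame* if it has a neighbourhood $O$ with $\sum_{P_r\cap mO}|\alpha_r|=O(\sigma m^D)$. By Step 2, all points near the centres $\mu_r\mathbf 1$ are tame.

Let $\lambda=\mu_1/(1-\mu_1)<1$. Let $K_r$ be the part of the $r$th real slice where all entries are at most $\lambda$. For any $x$ in that slice, let $\omega(x)$ be the real table with $r$th row $x$ and other rows
$$\frac{\mu_{r'}}{1-\mu_r}(\mathbf 1-x).$$
These other rows lie in the sets $K_{r'}$. Their distances from their centres are at most $\lambda$ times that of $x$.

Suppose $x\in K_r$. Then $\omega(x)$ is heavy: for $d\ge3$ it is simple, since $\mu_1\le0.38$ gives $\lambda\le1-\mu_1$. The other two rows have positive entries, so each point of $P_r$ near $mx$ belongs to at least $cm^D$ tables near $m\omega(x)$. On each such table, $|\alpha_r|$ is at most $\Delta$ plus the absolute values of the other two terms. Summing shows that $x$ is tame if the other two rows are tame.

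Since $\lambda<1$, induction outwards from the centres shows that every point of every $K_r$ is tame. By compactness, the sum of $|\alpha_r|$ over points within distance $cm$ of $mK_r$ is $O(\sigma m^D)$.

Finally, the partners of an arbitrary $x\in P_r$ lie in these neighbourhoods. Since $\Delta\ge0$, the number $\alpha_r^-(x)$ is at most the sum of the absolute values at its partners. Hence $\mathbb E\alpha_r^-=O(\sigma)$, and
$$\sum_r\mathbb E|\alpha_r|=\sigma+2\sum_r\mathbb E\alpha_r^-=O(\sigma).\qquad∎$$

## 5. The main inequality

Fix a sum-free set $S$ and an integer $k$ with $|k-un|\le n^{2/3}$. Put
$$m=n-2,\qquad N=n-1,\qquad\rho=\frac{1+|k-un|}n,\qquad\Gamma_k=\frac{|S_k|-|S|}{n^D}.$$

For $d\ge3$, let $S^1=S^2=S^3=S$. For $d=2$, assume in this section that $S\subseteq\{0.7n\le s<1.7n\}$, and define subsets of $[n]^2$ by
$$S^1=S^2=S\cup\{s\ge1.2n\},\qquad S^3=S\cup\{s<1.2n\}.$$
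In both cases, $(S^1+S^2)\cap S^3=\emptyset$.

### Fibres

Let $X=\{0,\dots,m\}^D$. A pair $(x,q)\in X\times\{0,\dots,m\}$ represents the point $\mathbf 1+(x,q)$ in roles $r=1,2$, and the point $n\mathbf 1-(x,q)$ in role $r=3$.

Let $F_r(x)$ be the set of $q$ for which the represented point lies in $S^r$. Let $\delta_r(x)$ be the number of points missing from $S^r$ on the entire corresponding line of $n$ points in direction $\mathbf e_d$.

Suppose $x+y+w=m\mathbf 1$. If $q\in F_1(x)$, none of the $N-q$ pairs $(q',q'')$ with $q+q'+q''=m$ lies in $F_2(y)\times F_3(w)$. With the convention $\min\emptyset=N$, this gives
$$\delta_1(x)\ge\min F_1(x)\ge N-\delta_2(y)-\delta_3(w).\tag{4}$$
The same holds with the roles permuted.

Define the *levels*
$$t_1(x)=t_2(x)=k-d-s(x),\qquad t_3(x)=dn-2k+1-s(x).$$
Whenever $x+y+w=m\mathbf 1$, the three levels sum to $N$. The pair $(x,q)$ represents a lower ($r=1$) or upper ($r=3$) outlier of $S_k$ exactly when $q<t_r(x)$.

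Write $t^*=\min(N,\max(0,t))$ and $g_r=\delta_r-t_r^*$. Thus $g_r\ge0$ on nonpositive levels. Call three levels with sum $N$ *tight* if all lie in $[0,N]$, or if two are nonpositive. Their starred values then also sum to $N$. So (4) g
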